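\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\Sig}{\Sigma}
\newcommand{\ot}{\otimes}
\newcommand{\co}{\colon}
\newcommand{\op}{^{\mathrm{op}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\per}{per}
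\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\md}{mod}
\numberwithin{equation}{section}

\begin{document}

\title[Quasi-categories with a cluster-tilting object]{Classification of stable quasi-categories with a cluster-tilting object}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the Hom-finite linear stable quasi-categories with a $d$-cluster-tilting object, for every $d\ge2$ and over any perfect field. For $d=2$, they correspond to finite-dimensional algebras equipped with an invertible bimodule and a non-degenerate Hochschild class of degree three.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Nakaoka and Palu \cite{NP}, the homotopy category of an exact quasi-category is extriangulated, and in the stable case one recovers the usual triangulation. Klemenc \cite{Kl} has since embedded every exact quasi-category into a stable one. The way back is much less understood: a triangulated category may have no enhancement \cite{RV}, or several \cite{RSV}. What has to be added to the homotopy category in order to recover the quasi-category?

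Categories with a cluster-tilting object $T$ are among the main examples in the theory. For them, it is known that nothing has to be added in two situations:
\begin{itemize}
\item for Calabi--Yau categories in which $\End(T)$ is hereditary and suitable negative extensions of $T$ vanish, by Keller and Reiten \cite{KR2} (see also \cite{Ha});
\item when $T$ is $d$-cluster-tilting and $\Sig^dT\cong T$, by the derived Auslander--Iyama correspondence of Jasso and Muro \cite{JM}.
\end{itemize}
Beyond these cases, the guiding problem has been Amiot's conjecture \cite{Am2} that $2$-Calabi--Yau categories with a cluster-tilting object come from quivers with potential. Keller and Liu \cite{KL} proved a variant in characteristic zero, assuming a Calabi--Yau structure on the enhancement.

In this article we give a complete classification, with no hypothesis of periodicity, of Calabi--Yau type, or on the characteristic. Let $\La$ be an algebra and $L$ an invertible bimodule. A class $\theta\in\HH_{d+1}(\La,L)$ induces maps
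\[
\Ext^j_{\La^e}(L,X)\longrightarrow\HH_{d+1-j}(\La,X).
\]
We call $\theta$ \emph{non-degenerate} if, for every simple bimodule $X$, these maps are injective for $2\le j\le d$ and surjective for $1\le j\le d-1$.

\begin{thm}[Theorem~\ref{ThmMain}]\label{ThmA}
Let $k$ be a perfect field and $d\ge2$. There is a bijection between
\begin{enumerate}
\item equivalence classes of pairs $(\C,T)$, where $\C$ is an idempotent complete $k$-linear stable quasi-category with $h\C$ Hom-finite, and $T$ is a $d$-cluster-tilting object;
\item isomorphism classes of triples $(\La,L,\theta)$, where $\La$ is a dg algebra with finite-dimensional homology concentrated in degrees $0,\dots,d-2$, where $L$ is an invertible bimodule, and $\theta\in\HH_{d+1}(\La,L)$ is non-degenerate.
\end{enumerate}
Here $\La$ is the truncation of the endomorphism dg algebra of $T$.
\end{thm}

For $d=2$, the algebra $\La$ is the ordinary algebra $\End_{h\C}(T)$, and $L$ can be read off from $\Hom(T,\Sig^2T)$. Thus the only information about $\C$ that $h\C$ may have lost is one vector in a finite-dimensional space. The two recognition theorems above are cases in which there is no choice for this vector (Corollary~\ref{CorUnique}). We also obtain two statements that do not mention enhancements.

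\begin{thm}[Theorems~\ref{ThmFamily} and \ref{ThmTwin}]\label{ThmB}
Let $k$ be algebraically closed.
\begin{enumerate}
\item A basic finite-dimensional algebra $\La$ is the endomorphism algebra of a $2$-cluster-tilting object in a Hom-finite triangulated category, enhanced or not, if and only if some $\HH_3(\La,L)$ with $L$ invertible contains a non-degenerate class. The category can then be chosen algebraic.
\item For $k=\mathbb{C}$, there is an algebra which arises in this way from uncountably many inequivalent $2$-Calabi--Yau triangulated categories.
\end{enumerate}
\end{thm}

The statement of Theorem~\ref{ThmA} and the plan of its proof are modelled on the classification of Poincar\'e complexes by fundamental triples, due to Hendriks \cite{He} and Turaev \cite{Tu} in dimension three and extended by Baues and Bleile \cite{BB}. Concerning Theorem~\ref{ThmB}~(1), necessary conditions on $\La$ were found in \cite{KR1,KZ}. The closest converse we know is the characterization of higher preprojective algebras, among graded algebras, by Amiot and Oppermann \cite{AO}. We do not settle Amiot's conjecture, nor whether the triangulation always determines $\theta$ (Question~\ref{Quest}).

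Section~\ref{SecNot} fixes the terminology. In Section~\ref{SecReg} we replace pairs $(\C,T)$ by certain connective dg algebras. This step is known in substance \cite{Am1,Gu,Ta,IYa,KaY}, and we prove the version we need. Section~\ref{SecClass} classifies these dg algebras. In Section~\ref{SecHo} we return to the homotopy category.

\section{Notations and terminology}\label{SecNot}

Throughout, $k$ is a perfect field, $D=\Hom_k(-,k)$, and $d\ge2$. Categories, functors and equivalences are $k$-linear. We model $k$-linear stable quasi-categories by pretriangulated dg categories \cite{Co}. Gradings are homological. Dg algebras are taken up to quasi-isomorphism, modules are objects of the derived quasi-category, and tensor products are derived. We write $\Hom$ for morphisms in a homotopy category. Modules are right modules unless stated otherwise, and $A$-bimodules are modules over $A^e=A\op\ot_kA$.

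\subsection{Weights}
A module $X$ is \emph{$n$-connective} if $H_iX=0$ for $i<n$. It is \emph{of finite type} if it is $n$-connective for some $n$ and every $H_iX$ is finite-dimensional. A dg algebra $A$ is \emph{admissible} if it is $0$-connective and of finite type. We then regard $\md H_0A$ as a category of $A$-modules, and put $\Sb=H_0A/\rad H_0A$. Since $k$ is perfect, the corresponding quotient for $A^e$ is $\Sb^e$. By a \emph{projective} module we mean a direct summand of a finite sum of copies of $A$.

The \emph{weights} of a module $X$ of finite type are the integers $i$ with $\Tor_i^A(X,\Sb)\ne0$. Take a projective cover of the lowest homology of $X$, pass to the cone, and repeat. This gives a filtration of $X$ whose $i$-th layer is $\Sig^iQ_i$, with $Q_i$ projective and $Q_i\ot_A\Sb=\Tor_i^A(X,\Sb)$. The following facts result, for modules of finite type.
\begin{itemize}
\item[(W1)] $X$ is $n$-connective if and only if its weights are $\ge n$, and perfect if and only if it has finitely many weights. A morphism that is bijective on $\Tor^A_*(-,\Sb)$ is invertible.
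\item[(W2)] For each $n$ there is a triangle $X_{\le n}\to X\to X_{>n}$ that separates the weights $\le n$ from the others. Its first term is perfect.
\item[(W3)] $\Hom(X,Y)=0$ if $X$ has weights $\le n$ and $Y$ is $(n+1)$-connective.
\item[(W4)] The functor $X\mapsto X^\dag=\Sig^{d+1}\RHom_A(X,A)$ is a duality between perfect right and left modules, and $\Tor_i(\Sb,X^\dag)$ is dual to $\Tor_{d+1-i}(X,\Sb)$.
\item[(W5)] If a morphism $A\to A'$ of admissible dg algebras is bijective on $H_0$, then $-\ot_AA'$ preserves weights, hence detects isomorphisms.
\end{itemize}
For a perfect bimodule $X$, the dual $X^\dag$ is taken over $A^e$ and regarded as a bimodule. For $N\in\md H_0A$ we then have
\begin{equation}\label{EqDual}
(N\ot_AX)^\dag\cong X^\dag\ot_ADN,
\end{equation}
and symmetrically for left modules. We call $A$ \emph{smooth} if it is perfect over $A^e$.

\subsection{Pairs and triples}
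An object $T$ of a Hom-finite idempotent complete triangulated category $\T$ is \emph{$d$-cluster-tilting} if $\Hom(T,\Sig^iT)=0$ for $0<i<d$ and
\[
\T=\add T*\Sig\add T*\dots*\Sig^{d-1}\add T .
\]
This condition is self-dual, and is equivalent to the usual definition (see \cite[Theorem~3.1]{IYo}). A \emph{cluster-tilting pair} is a pair $(\C,T)$ as in Theorem~\ref{ThmA}~(1).

\begin{dfn}
Let $\La$ be an admissible dg algebra with $H_i\La=0$ for $i>d-2$.
\begin{enumerate}
\item A bimodule $L$ is \emph{invertible} if it is projective on each side and $H_0L$ is an invertible $H_0\La$-bimodule.
\item We put $\HH_i(\La,X)=H_i(\La\ot_{\La^e}X)$. A class $\theta\in\HH_{d+1}(\La,L)$ sends a morphism $\alpha\co L\to\Sig^jX$ to $(1\ot\alpha)(\theta)\in\HH_{d+1-j}(\La,X)$. It is \emph{non-degenerate} if, for every simple bimodule $X$, this map is injective for $2\le j\le d$ and surjective for $1\le j\le d-1$.
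\item A \emph{fundamental triple} is a triple $(\La,L,\theta)$ with $L$ invertible and $\theta$ non-degenerate. An isomorphism of triples is an equivalence of dg algebras together with a compatible isomorphism of bimodules that matches the classes.
\end{enumerate}
\end{dfn}

\section{Regular dg algebras}\label{SecReg}

\begin{dfn}
An admissible dg algebra $\Ga$ is \emph{regular} if every simple left or right module $S$ is perfect and $S^\dag$ is simple.
\end{dfn}

In this case $\dag$ is an exact duality between the finite-dimensional left and right $H_0\Ga$-modules. By (W4), all of these have weights in $[0,d+1]$.

\begin{prop}\label{PropReg}
For a cluster-tilting pair $(\C,T)$, let $E$ be the endomorphism dg algebra of $T$ and $\Ga=\tau_{\ge0}E$. Then $(\C,T)\mapsto\Ga$ is a bijection from equivalence classes of cluster-tilting pairs to equivalence classes of regular dg algebras. Moreover, naturally in $N\in\md H_0\Ga$,
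\begin{equation}\label{EqDag}
N^\dag\cong\Hom_{H_0\Ga}\big(N,\Hom(T,\Sig^dT)\big).
\end{equation}
\end{prop}
\begin{proof}
\emph{Step 1: $\Ga$ is regular.} Identify $\C$ with $\per E$ and $T$ with $E$. Put $F=-\ot_\Ga E$, and let $GX=\tau_{\ge0}X$, viewed as a $\Ga$-module. Let $X\in\add T*\dots*\Sig^j\add T$ with $j\le d-1$. We claim that $GX$ has weights in $[0,j]$ and that the counit $FGX\to X$ is invertible. This is clear for $j=0$. Otherwise there is a triangle $X'\to T_0\to X$ with $T_0\in\add T$ and $X'\in\add T*\dots*\Sig^{j-1}\add T$. Since $\Hom(T,\Sig X')=0$, its image under $G$ is a triangle, and the claim follows by induction.

Given $N\in\md H_0\Ga$, choose a morphism $T_1\to T_0$ in $\add T$ that presents $N$, and let $X$ be its cone. Then $N=\Hom(T,X)$, and there is a truncation triangle
\begin{equation}\label{EqTrunc}
\Sig G(\Sig^{-1}X)\longrightarrow GX\longrightarrow N .
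\end{equation}
Hence $N$ has weights in $[0,d+1]$ and $FN=0$. In particular $\RHom_\Ga(N,E)=0$. The cone of $\Ga\to E$ is $\tau_{\le-d}E$, so
\[
N^\dag\cong\Sig^d\RHom_\Ga(N,\tau_{\le-d}E).
\]
The right-hand side has homology in degrees $\le0$, while $N^\dag$ is $0$-connective by (W4). So $N^\dag$ is concentrated in degree $0$, and \eqref{EqDag} holds. Applying this to $\C\op$ as well, we see that $\dag$ is an exact duality between left and right $H_0\Ga$-modules. It therefore preserves simple modules.

\emph{Step 2: the inverse construction.} Let $\Ga$ be regular. Let $\N\subseteq\per\Ga$ consist of the modules with finite-dimensional total homology, and put $\C_\Ga=\per\Ga/\N$. For $X$ perfect, $\tau_{<m}X$ lies in $\N$, and any morphism from $X$ to an object of $\N$ vanishes on $\tau_{\ge m}X$ for large $m$. Hence
\[
\Hom_{\C_\Ga}(X,Y)=\varinjlim{}_m\Hom_\Ga(\tau_{\ge m}X,Y).
\]
For $N\in\md H_0\Ga$ we have $\Hom(\Sig^jN,\Sig^b\Ga)=0$ unless $b-j=d+1$. So if $X$ is $0$-connective and $Y$ has weights $\le d-1$, there is no non-zero morphism from $\tau_{<m}X$ to $Y$ or to $\Sig Y$. In this case we obtain
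\begin{equation}\label{EqFF}
\Hom_\Ga(X,Y)\cong\Hom_{\C_\Ga}(X,Y).
\end{equation}
In particular, the image $T$ of $\Ga$ satisfies $\Hom(T,\Sig^iT)=0$ for $0<i<d$, and the connective cover of its endomorphism dg algebra is $\Ga$.

Let $\F\subseteq\per\Ga$ consist of the modules with weights in $[0,d-1]$, and let $\X$ be its essential image in $h\C_\Ga$. The module $\tau_{<m}X$ has weights $\le m+d$. So if $X$ has weights $\le m+d-1$, then $\tau_{\ge m}X$ lies in $\Sig^m\F$. It follows that every object lies in some $\Sig^m\X$, and that $\X\subseteq\Sig\X$. The same argument for $\Ga\op$, transported by the duality $\Sig^{d-1}\RHom_\Ga(-,\Ga)$, gives $\X\subseteq\Sig^{-1}\X$. Thus $\X=h\C_\Ga$. By \eqref{EqFF}, $h\C_\Ga\simeq h\F$ is Hom-finite and idempotent complete, and $T$ is $d$-cluster-tilting.

\emph{Step 3.} If $\Ga$ comes from $(\C,T)$, then $F$ kills $\N$ and induces a functor $\C_\Ga\to\C$, which is essentially surjective by Step 1. For $Y\in\F$, the cone $Y\ot_\Ga\tau_{\le-d}E$ of $Y\to FY$ has homology in negative degrees. Hence $\Hom(\Ga,Y)\to\Hom(T,FY)$ is bijective. Since every object of $\C_\Ga$ comes from $\F$, and $\Ga$ generates, the functor is fully faithful.
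\end{proof}

\begin{rem}
By \eqref{EqFF}, $\F\to\C$ is an equivalence of quasi-categories. As $\F$ is extension-closed in $\per\Ga$, this puts a second exact structure on $\C$. By \cite{NP} it induces an external triangulation of $h\C$, namely the relative one in which $T$ is projective.
\end{rem}

\section{Classification of regular dg algebras}\label{SecClass}

In this section, $\La$ is an admissible dg algebra with $H_i\La=0$ for $i>d-2$. A \emph{thickening} is a morphism $\Ga\to\La$ of admissible dg algebras that is bijective on $H_i$ for $i\le d-2$. We first show that a thickening of small dimension amounts to a bimodule over $\La$, and then that this bimodule amounts to a Hochschild class.

\subsection{Linearization of thickenings}
For a $0$-connective dg algebra $B$ over $\La$, let $I_B$ be the fibre of $B\to\La$. Put
\[
P(B)=\La\ot_B\La=B\ot_{B^e}\La^e,
\]
and let $K(B)$ be the fibre of the multiplication $\mu\co P(B)\to\La$. As a morphism of $\La$-$B$-bimodules, $\mu$ is split by $\La\ot_BB\to P(B)$. Thus $K(B)\cong\La\ot_B\Sig I_B$, and there is a natural triangle of $B$-bimodules
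\[
\Sig I_B\overset{h}{\longrightarrow}K(B)\longrightarrow\Sig I_B\ot_B\Sig I_B .
\]
For a thickening $\Ga$, the module $I_\Ga$ is $(d-1)$-connective, so the third term is $2d$-connective. Since $d\ge2$, it follows that $K(\Ga)$ is $d$-connective and that
\begin{equation}\label{EqHur}
h\co H_iI_\Ga\to H_{i+1}K(\Ga)\ \text{is bijective for $i\le d-1$ and surjective for $i=d$.}
\end{equation}

Let $n\ge0$, let $Q$ be a projective $B$-bimodule, and let $z\co\Sig^{n-1}Q\to I_B$. The algebra $B\langle z\rangle$ over $\La$ obtained by \emph{attaching $n$-cells} is the homotopy push-out of the two morphisms $T_B(\Sig^{n-1}Q)\to B$ given by $z$ and by $0$. For $Q=B^e$, this adjoins a free generator of degree $n$ with differential $z$. The universal property and the standard bimodule resolution of a free extension give the following.
\begin{itemize}
\item[(C1)] Extensions of a morphism $f\co B\to\Ga$ over $\La$ to $B\langle z\rangle$ correspond to null-homotopies of $fz\co\Sig^{n-1}Q\to I_\Ga$.
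\item[(C2)] $P(B\langle z\rangle)$ is the cofibre, over $\La$, of the composite
\[
\Sig^nQ\ot_{B^e}\La^e\to K(B)\to P(B),
\]
whose first morphism is adjoint to $h\circ\Sig z$. The extension of $P(f)$ induced by a null-homotopy of $fz$ is given by its image under $h$.
\item[(C3)] If $B$ is smooth, so is $B\langle z\rangle$.
\end{itemize}
We call $B$ \emph{$n$-cellular} if it is obtained from $k$ by finitely many attachments of cells of degree $\le n$. Then $P(B)$ has weights in $[0,n+1]$.

\begin{lem}\label{LemReal}
Let $P\to\La$ be a morphism of bimodules with $d$-connective fibre, where $P$ is perfect with weights $\le d+1$. There is a $d$-cellular thickening $\Ga$ with $P(\Ga)\cong P$ over $\La$.
\end{lem}
\begin{proof}
First, a smooth $0$-connective dg algebra $B$ with $H_0B$ finite-dimensional is admissible. Indeed, by smoothness all finite-dimensional $H_0B$-modules are perfect. If $\tau_{<m}B$ has finite-dimensional homology, then it is perfect, hence so is $\tau_{\ge m}B$. Thus $H_mB$ is finitely generated over $H_0B$.

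The algebra $H_0\La$ is finitely presented. By the previous paragraph we can therefore kill $H_{-1}I,\dots,H_{d-2}I$ in turn with finitely many cells, starting from $k$. This gives a $(d-1)$-cellular thickening $B$.

Let $K$ be the fibre of $P\to\La$. By (W3), $P(B)\to\La$ lifts to $P$. The cone $C$ of the lift is also the cone of $K(B)\to K$, so it has weights in $[d,d+1]$. Write it as an extension $\Sig^dQ_0\to C\to\Sig^{d+1}Q_1$ with $Q_0,Q_1$ projective. The composite $\Sig^dQ_0\to\Sig K(B)$ is zero by (W3). So $\Sig^dQ_0\to C$ lifts to $K$, and we get a triangle
\[
\Sig^dQ_1\overset{u}{\longrightarrow}K(B)\oplus\Sig^dQ_0\longrightarrow K .
\]
The $Q_i$ lift to projective $B$-bimodules, since $H_0B^e=H_0\La^e$. Attaching $(d-1)$-cells indexed by $Q_0$ along zero gives a thickening $B'$ with $K(B')=K(B)\oplus\Sig^dQ_0$. By \eqref{EqHur}, $u$ comes from a morphism $z$ to $I_{B'}$. By (C2), $\Ga=B'\langle z\rangle$ has the required property.
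\end{proof}

\begin{lem}\label{LemLift}
Let $B$ be $d$-cellular over $\La$, and let $\Ga$ be a thickening. Every morphism $\varphi\co P(B)\to P(\Ga)$ over $\La$ is homotopic over $\La$ to $P(f)$, for some $f\co B\to\Ga$ over $\La$.
\end{lem}
\begin{proof}
For $B=k$, the bimodule $P(B)$ is free and $H_0K(\Ga)=0$, so there is only one $\varphi$ up to homotopy. Suppose that the lemma holds for $B$, and let $\varphi$ be defined on $P(B\langle z\rangle)$, with $z\co\Sig^{n-1}Q\to I_B$ and $n\le d$. We may assume that $\varphi$ restricts to $P(f)$. By (C2), it is then given by a null-homotopy of $h\circ\Sig(fz)$.

Since $h$ is injective on $H_{n-1}I_\Ga$, the morphism $fz$ is null-homotopic. The classes of null-homotopies of $fz$ and of $h\circ\Sig(fz)$ are torsors under $\Hom(H_0Q,H_nI_\Ga)$ and $\Hom(H_0Q,H_{n+1}K(\Ga))$. By \eqref{EqHur}, the first group maps onto the second. So some null-homotopy of $fz$ induces the given one, and we conclude by (C1) and (C2).
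\end{proof}

\begin{prop}\label{PropLin}
Let $\Ga,\Ga'$ be thickenings such that $P(\Ga)\cong P(\Ga')$ over $\La$, and suppose that this bimodule has weights $\le d+1$. Then $\Ga\simeq\Ga'$ over $\La$.
\end{prop}
\begin{proof}
By Lemmas~\ref{LemReal} and \ref{LemLift}, there is a thickening $B$ with morphisms to $\Ga$ and to $\Ga'$ that induce isomorphisms on $P$. It remains to see that such a morphism $f\co B\to\Ga$ is an equivalence. Now $P(f)$ is obtained from $\La\ot_B\Ga\to\La$ by applying $-\ot_\Ga\La$. By (W5), the latter morphism is invertible. Hence $\La\ot_Bf$ is invertible, and so is $f$, again by (W5).
\end{proof}

\subsection{Factorizations of a Hochschild class}
For a perfect $\La$-bimodule $P$, let $\mathrm{can}\in H_{d+1}(P\ot_{\La^e}P^\dag)$ correspond to the identity of $P$.

\begin{dfn}
Let $L$ be invertible. A \emph{factorization} of $\theta\in\HH_{d+1}(\La,L)$ is a bimodule $P$ with weights in $[0,d+1]$, together with morphisms $\mu\co P\to\La$ and $\nu\co P^\dag\to L$ with $d$-connective fibres, such that $\theta=(\mu\ot\nu)(\mathrm{can})$.
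\end{dfn}

The next lemma is an instance of the uniqueness of weight decompositions that avoid some weights, as in \cite{Wi}.

\begin{lem}\label{LemFact}
A class $\theta$ has a factorization if and only if it is non-degenerate. In that case $P$ is determined by $\theta$ up to isomorphism over $\La$.
\end{lem}
\begin{proof}
Fix $L'=L_{\le d+2}$. The cone of $L'\to L$ is $(d+3)$-connective. Hence
\[
\HH_{d+1}(\La,L)=\HH_{d+1}(\La,L')=\Hom(L'^\dag,\La),
\]
and morphisms from a bimodule with weights $\le d+1$ to $L$ lift uniquely to $L'$. Let $Z$ be the cone of $\theta\co L'^\dag\to\La$. For $X$ simple and $i\ge0$, we have $\Tor_i(L'^\dag,X)=\Ext^{d+1-i}(L,X)$. The long exact sequence of $\Tor$ thus shows that $\theta$ is non-degenerate if and only if $Z$ has no weight in $[2,d]$.

Given a factorization, lift $\nu$ to $\nu'\co P^\dag\to L'$. Then $\theta$ is the composite of $\nu'^\dag\co L'^\dag\to P$ and $\mu$. The octahedral axiom gives a triangle
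\[
U\longrightarrow Z\longrightarrow W,
\]
where $U$ is the cone of $\nu'^\dag$ and $W$ is the cone of $\mu$. Here $W$ is $(d+1)$-connective. The bimodule $U$ is the dual of the fibre of $\nu'$, so it has weights $\le1$ by (W4). Thus $\theta$ is non-degenerate. For every $3$-connective $Y$ we have $\Hom(U,Y)=\Hom(\Sig U,Y)=0$. So $Z\to W$ is the universal morphism from $Z$ to a $3$-connective bimodule. Therefore $\theta$ determines the composite $\La\to Z\to W$, and hence its fibre $P\to\La$.

Conversely, let $\theta$ be non-degenerate. Put $U=Z_{\le1}$ and $W=Z_{>1}$, so that $W$ is $(d+1)$-connective. Let $\mu\co P\to\La$ be the fibre of $\La\to W$. Then $P$ is $0$-connective, and $\theta$ factors through a triangle $L'^\dag\to P\to U$. So $P$ has weights in $[0,d+1]$. The dual morphism $P^\dag\to L'$ has the $d$-connective fibre $U^\dag$, and composing it with $L'\to L$ gives $\nu$.
\end{proof}

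\subsection{The fundamental triple of a regular dg algebra}
If a thickening $\Ga$ is smooth, we write $\Theta$ for the bimodule dual $\Ga^\dag$. By base change and \eqref{EqDual},
\begin{equation}\label{EqTheta}
P(\Ga)^\dag\cong\La\ot_\Ga\Theta\ot_\Ga\La,\qquad N^\dag\cong\Theta\ot_\Ga DN\quad(N\in\md H_0\Ga).
\end{equation}

\begin{prop}\label{PropRegFact}
A thickening $\Ga$ is regular if and only if $P=P(\Ga)$ has weights in $[0,d+1]$ and there is a morphism $\nu\co P^\dag\to L$ with $d$-connective fibre and $L$ invertible. In that case $\nu$ identifies $L$ with $\tau_{\le d-2}P^\dag$.
\end{prop}
\begin{proof}
The last assertion is clear, since $L$ has no homology above degree $d-2$. The weights of $P$, and of $\Ga$ as a bimodule, are the degrees in which $\Tor^\Ga_*(\Sb,\Sb)$ is non-zero. So under either hypothesis they lie in $[0,d+1]$, the algebra $\Ga$ is smooth, and its simple modules are perfect.

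Suppose that $\Ga$ is regular. By \eqref{EqTheta}, $\Theta\ot_\Ga-$ is an exact autoequivalence of the category of finite-dimensional left $H_0\Ga$-modules. Thus $\Theta$ is projective as a right module, and $H_0\Theta$ is invertible. By symmetry, $\Theta$ is also projective as a left module. Consequently
\[
\Theta\ot_\Ga\La\cong\tau_{\le d-2}\Theta\cong\La\ot_\Ga\Theta
\]
is, as a left $\Ga$-module, a summand of a sum of copies of $\La$. So $P^\dag$ is, as a left $\La$-module, a summand of a sum of copies of $P\cong\La\oplus K(\Ga)$. It follows that $H_{d-1}P^\dag=0$ and that $L=\tau_{\le d-2}P^\dag$ is projective on the left. By symmetry it is projective on the right, and $H_0L=H_0\Theta$ is invertible.

Conversely, suppose that $\nu$ is given, and let $S$ be a simple right module. Then $S'=L\ot_\La DS$ is a simple left module. By \eqref{EqTheta}, $\nu$ induces a morphism
\[
\La\ot_\Ga S^\dag\cong P^\dag\ot_\La DS\longrightarrow S'
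\]
with $d$-connective fibre. Hence $S^\dag$ is $0$-connective with $H_0S^\dag=S'$, and this morphism factors as
\[
\La\ot_\Ga S^\dag\xrightarrow{\ 1\ot\varphi\ }\La\ot_\Ga S'\longrightarrow S',
\]
where $\varphi\co S^\dag\to S'$ is the truncation. The second morphism has the $d$-connective fibre $K(\Ga)\ot_\La S'$. Applying $\Sb\ot_\La-$, we find that $\varphi$ is bijective on $\Tor_i^\Ga(\Sb,-)$ for $i\le d-1$.

The same argument applies to left modules. In particular $S'^\dag$ is $0$-connective with simple $H_0$. The morphism $\varphi^\dag\co S'^\dag\to S$ is non-zero, so up to isomorphism it is the truncation of $S'^\dag$. Hence $\varphi^\dag$ is bijective on $\Tor_i$ for $i\le d-1$. By (W4), $\varphi$ is then bijective on $\Tor_i$ for $i\ge2$. Since $d\ge2$, all degrees are covered, and $\varphi$ is invertible by (W1). Thus $S^\dag$ is simple, and symmetrically for left modules.
\end{proof}

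To a cluster-tilting pair $(\C,T)$, with regular dg algebra $\Ga$, we associate
\[
\La=\tau_{\le d-2}\Ga,\qquad L=\tau_{\le d-2}\big(P(\Ga)^\dag\big),\qquad\theta=(\mu\ot\nu)(\mathrm{can}).
\]

\begin{thm}\label{ThmMain}
The assignment $(\C,T)\mapsto(\La,L,\theta)$ is a bijection from equivalence classes of cluster-tilting pairs to isomorphism classes of fundamental triples.
\end{thm}
\begin{proof}
By Proposition~\ref{PropReg}, we may replace pairs by regular dg algebras. By Proposition~\ref{PropRegFact}, $L$ is invertible and $P(\Ga)$ is a factorization of $\theta$. So $\theta$ is non-degenerate by Lemma~\ref{LemFact}.

If $\Ga$ and $\Ga'$ have isomorphic triples, we use the isomorphism to regard both as thickenings of the same $\La$. Then $P(\Ga)\cong P(\Ga')$ over $\La$ by Lemma~\ref{LemFact}, and $\Ga\simeq\Ga'$ by Proposition~\ref{PropLin}.

Finally, let $(\La,L,\theta)$ be a fundamental triple. Lemma~\ref{LemFact} gives a factorization $P$, and Lemma~\ref{LemReal} gives a thickening $\Ga$ with $P(\Ga)\cong P$ over $\La$. By Proposition~\ref{PropRegFact}, $\Ga$ is regular and its triple is the given one.
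\end{proof}

\section{Comparison with the homotopy category}\label{SecHo}

\subsection{Recognition theorems}
In this subsection we consider pairs such that $\Hom(T,\Sig^{-i}T)=0$ for $0<i<d-1$. This is no condition when $d=2$. Then $\La=\End_{h\C}(T)$ is an ordinary algebra, and we write $Z(\La)$ for its centre. By \eqref{EqDag} and \eqref{EqTheta}, naturally in $N$,
\begin{equation}\label{EqL}
L\ot_\La DN\cong\Hom_\La\big(N,\Hom(T,\Sig^dT)\big).
\end{equation}
So $L$ is determined by the bimodule $\Hom(T,\Sig^dT)$. In particular $L\cong\La$ when $h\C$ is $d$-Calabi--Yau. We let $Z(\La)$ act on $L$ from the left.

\begin{lem}\label{LemUnit}
If $z\in Z(\La)$ and $z\theta$ is non-degenerate, then $(\La,L,z\theta)\cong(\La,L,\theta)$.
\end{lem}
\begin{proof}
Let $e$ be the largest central idempotent such that $ez$ is nilpotent. If $X$ is a simple bimodule with $eX=X$, then $zX=0$, so $z\theta$ induces the zero map on $\Ext^2(L,X)$. By non-degeneracy this group vanishes. Thus $eL$ has projective dimension $\le1$ over $\La^e$, and $e\theta=0$. Hence $z\theta=\big((1-e)z+e\big)\theta$, and $(1-e)z+e$ is an automorphism of $L$.
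\end{proof}

\begin{cor}\label{CorUnique}
Suppose that $\HH_{d+1}(\La,L)=Z(\La)\theta$. Then, among the pairs considered in this subsection, $(\C,T)$ is determined by $\La$ and the bimodule $\Hom(T,\Sig^dT)$. The hypothesis holds in each of the following cases.
\begin{enumerate}
\item $\La$ is hereditary.
\item $H_0(M\ot_{\La^e}L)=0$, where $M=\Hom(T,\Sig^{1-d}T)$. This includes the case $\Sig^dT\cong T$, in which $M=0$.
\end{enumerate}
\end{cor}
\begin{proof}
The first assertion follows from Theorem~\ref{ThmMain} and Lemma~\ref{LemUnit}. In case (1) we have $\HH_{d+1}(\La,L)=0$. For (2), the lowest homology of $K(\Ga)$ is $H_dK(\Ga)=M$, by \eqref{EqHur}. This gives an exact sequence
\[
H_{d+1}(P(\Ga)\ot_{\La^e}L)\longrightarrow\HH_{d+1}(\La,L)\longrightarrow H_0(M\ot_{\La^e}L).
\]
Its first term is $\Hom(P(\Ga)^\dag,L)=\End_{\La^e}(L)=Z(\La)$, and the first map is $z\mapsto z\theta$.
\end{proof}

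Case (1) recovers the recognition theorem of \cite{KR2}. Case (2) recovers, and extends, the reconstruction of $(\C,T)$ from $\La$ and an invertible bimodule in \cite{JM}.

\subsection{What the triangulation remembers}
From now on, $d=2$. For $N\in\md\La$, the bimodule morphism $\La\to DN\ot_kN$ sends $\theta$ to a class
\[
\theta_N\in\HH_3\big(\La,(L\ot_\La DN)\ot_kN\big)=\Tor_3^\La(N,L\ot_\La DN).
\]

\begin{prop}\label{PropToda}
The classes $\theta_N$ depend only on $T$ and the triangulated category $h\C$, where $L$ is described by \eqref{EqL}.
\end{prop}
\begin{proof}
Put $R=N\ot_\La P(\Ga)=N\ot_\Ga\La$. By \eqref{EqDual}, $\mu$ and $\nu$ induce morphisms $\mu_N\co R\to N$ and $\nu_N\co R^\dag\to L\ot_\La DN$, and $\theta_N$ is the image under $\mu_N\ot\nu_N$ of the canonical element of $H_3(R\ot_\La R^\dag)$. We describe $R$, $\mu_N$ and $\nu_N$ in terms of $h\C$, up to universal signs.

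Choose $T_1\to T_0$ in $\add T$ presenting $N$, and triangles
\begin{equation}\label{EqAngle}
Y\to T_1\to T_0\to\Sig Y,\qquad T_3\to T_2\to Y\to\Sig T_3
\end{equation}
with $T_2,T_3\in\add T$. In the notation of the proof of Proposition~\ref{PropReg}, $G\Sig Y$ is the cone of $GT_1\to GT_0$, and $GY$ is the cone of $GT_3\to GT_2$. By \eqref{EqTrunc}, $N$ is the cone of $\Sig GY\to G\Sig Y$. Hence $R$ is the complex $\Hom(T,T_\bullet)$, and $\mu_N$ is its augmentation.

The degree zero term of $R^\dag$ is $\Hom(T_3,T)$. The morphism $\nu_N$ sends $g\co T_3\to T$ to the composite
\[
N\to\Sig^2GY\to\Sig^3GT_3\to\Sig^3\Ga,
\]
an element of $N^\dag$. Let $g'$ be the composite $Y\to\Sig T_3\to\Sig T$. As a morphism of $\Ga$-modules $Y\to\Sig E$, it maps the truncation triangle $GY\to Y\to\tau_{<0}Y$ to the triangle $\Sig\Ga\to\Sig E\to\Sig\tau_{\le-2}E$. The connecting morphism of the first triangle restricts to the one of \eqref{EqTrunc}, and that of the second defines \eqref{EqDag}. By naturality, \eqref{EqDag} therefore identifies $\nu_N(g)$ with the map
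\[
N=\Hom(T,\Sig Y)\longrightarrow\Hom(T,\Sig^2T)
\]
induced by $\Sig g'$. This only involves the triangles \eqref{EqAngle}.
\end{proof}

\begin{cor}\label{CorEnh}
Suppose that every $\eta\in\HH_3(\La,L)$ with $\eta_N=0$ for all $N$ lies in $Z(\La)\theta$. Then $\C$ is, up to equivalence, the only $k$-linear enhancement of $h\C$.
\end{cor}
\begin{proof}
By Proposition~\ref{PropToda}, another enhancement has a triple $(\La,L,\theta')$ with $\theta'-\theta\in Z(\La)\theta$. Apply Lemma~\ref{LemUnit} and Theorem~\ref{ThmMain}.
\end{proof}

\begin{question}\label{Quest}
Does the conclusion of Corollary~\ref{CorEnh} hold for every cluster-tilting pair with $d=2$?
\end{question}

The next result shows that $\theta$ cannot be omitted from the classification, even for triangulated categories. Let $k=\mathbb{C}$. Take the quiver with vertices $1,2$, two loops $x_i,y_i$ at each vertex $i$, and one arrow $1\to2$. For $\lambda\in\mathbb{C}^\times$, put
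\[
W_\lambda=W(x_1,y_1)+\lambda W(x_2,y_2),\qquad W(x,y)=\tfrac13x^3+\tfrac13y^3-\tfrac12(xy)^2 .
\]
The complete Jacobian algebra $\La$ of $W_\lambda$ does not depend on $\lambda$. The Jacobian algebra of $W$ is
\[
A=\mathbb{C}\langle\!\langle x,y\rangle\!\rangle/(x^2-yxy,\ y^2-xyx).
\]
Here $x^2y=y(x^2y)x$, so $x^2y=0$ by completeness. Similarly $yx^2$, $xy^2$ and $y^2x$ vanish. Thus $A$ is spanned by
\[
1,\ x,\ y,\ xy,\ yx,\ xyx,\ yxy,\ s=x^3=y^3=(xy)^2=(yx)^2,
\]
and $\rad^5A=0$. These rules define a right $A$-module with the eight elements as a basis, so they are a basis of $A$. In particular $\La$ is finite-dimensional. By \cite{Am1} and \cite[Appendix]{KY}, the complete Ginzburg dg algebra $\Ga_\lambda$ is then regular, and the homotopy category $\T_\lambda$ of $\C_{\Ga_\lambda}$ is $2$-Calabi--Yau. Its cluster-tilting object $T_\lambda$ has endomorphism algebra $\La$.

\begin{thm}\label{ThmFamily}
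For $\lambda\ne\lambda'$, no triangle equivalence $\T_\lambda\to\T_{\lambda'}$ sends $T_\lambda$ to $T_{\lambda'}$. The categories $\T_\lambda$ fall into uncountably many equivalence classes.
\end{thm}
\begin{proof}
The complex $P(\Ga_\lambda)$ is generated, in degrees $0$ to $3$, by the vertices, the arrows $b$, the opposite arrows $b^*$, and the loops $t_i$. Its last differential comes from $d\big(\sum t_i\big)=\sum[b,b^*]$ and does not depend on $\lambda$. It identifies $L$ with $\La$, in such a way that the generator dual to $t_i$ goes to the idempotent $e_i$.

Each class $\theta_{S_i}$ is then a linear form on $\Ext^3_\La(S_i,S_i)$, namely restriction to $\Ga_\lambda$ followed by evaluation on $t_i$. It defines a cubic form $c_i(\xi)=\theta_{S_i}(\xi^3)$ on $\Ext^1_\La(S_i,S_i)$. Yoneda products over $\Ga_\lambda$ are dual to the quadratic part of its differential. Hence, up to signs independent of $\lambda$,
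\[
c_1(\xi)=\xi(x_1)^3+\xi(y_1)^3,\qquad c_2(\xi)=\lambda\big(\xi(x_2)^3+\xi(y_2)^3\big).
\]
As $\La$ is connected, another identification $L\cong\La$ multiplies $c_1$ and $c_2$ by the same scalar. By Proposition~\ref{PropToda}, an equivalence sending $T_\lambda$ to $T_{\lambda'}$ gives an automorphism of $\La$ that matches the pairs $(c_1,c_2)$ up to a common scalar. It fixes both simple modules, because of the arrow $1\to2$, and induces automorphisms of the two quotients isomorphic to $A$. To get $\lambda=\lambda'$, it suffices to show that every automorphism $g$ of $A$ preserves the form $\xi(x)^3+\xi(y)^3$.

We have $g(x)^2,g(y)^2\in\rad^3A$. So, after possibly exchanging $x$ and $y$, we have $g(x)\equiv\alpha x$ and $g(y)\equiv\beta y$ modulo $\rad^2A$. For $q\in\rad^2A$, the elements $x^2q$, $xqx$ and $qx^2$ vanish. Hence $g(x^3)=\alpha^3s$, and likewise $g(y^3)=\beta^3s$. Also $g((xy)^2)=\alpha^2\beta^2s$. Thus $\alpha^3=\beta^3=\alpha^2\beta^2$, which forces $\alpha^3=\beta^3=1$, as required.

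Rigid objects of $\T_\lambda$ are determined by their indices \cite{DK}, so there are countably many. By the first assertion, each $\T_\lambda$ is therefore equivalent to at most countably many others.
\end{proof}

\subsection{Triangulated categories without enhancement}

\begin{thm}\label{ThmTwin}
Let $k$ be algebraically closed, and let $\La$ be a basic finite-dimensional algebra. The following are equivalent.
\begin{enumerate}
\item $\La\cong\End(T)$ for a $2$-cluster-tilting object $T$ of a Hom-finite idempotent complete triangulated category $\T$.
\item The same holds with $\T=h\C$ for a $k$-linear stable quasi-category $\C$.
\item There are an invertible bimodule $L$ and a non-degenerate class in $\HH_3(\La,L)$.
\end{enumerate}
\end{thm}
\begin{proof}
By Theorem~\ref{ThmMain}, (2) and (3) are equivalent, and (2) clearly implies (1). Assume (1). We construct a factorization, first for each simple module and then over $\La^e$.

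\emph{Step 1.} The functor $\Hom(T,-)$ induces an equivalence $\T/[\Sig T]\simeq\md\La$ \cite{KZ,IYo}. Dually, $\Hom(-,\Sig^2T)$ induces a duality between $\T/[\Sig T]$ and $\md\La\op$. Together they give a duality $N\mapsto N^\circ$ between right and left modules.

Let $S$ be a simple right module. Choose triangles \eqref{EqAngle} in $\T$ for $N=S$, and put $R_S=\Hom(T,T_\bullet)$. Since $\Hom(T,\Sig T)=0$, their long exact sequences give
\[
H_0R_S=S,\qquad H_0R_S^\dag=\Hom(Y,\Sig T)=S^\circ,\qquad H_1R_S=0=H_1R_S^\dag .
\]
Removing contractible summands, we assume that $R_S$ is minimal. In degrees $\le2$, it is then the minimal resolution of $S$, plus a projective module in degree $2$ with zero differential. The same holds for $R_S^\dag$ and the simple left module $S^\circ$.

\emph{Step 2.} Let $S'$ be another simple right module, and let $S''$ satisfy $S''^\circ=DS'$. The multiplicity of the projective cover of $S'$ in $(R_S)_2$ is $\dim\Ext^1(S^\circ,DS')$. The multiplicity of the projective cover of $DS$ in $(R_{S''}^\dag)_2$ is $\dim\Ext^1(S'',S)$. These numbers agree, because $(-)^\circ$ is a duality.

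We can therefore add a projective bimodule, with zero differential, to the degree $2$ term of the minimal bimodule resolution of $\La$, so as to obtain a complex $P_2\to P_1\to P_0$ with
\[
S\ot_\La P_{\le2}\cong(R_S)_{\le2},\qquad P_{\le2}\ot_\La S^\circ\cong(R_S^\dag)_{\le2}
\]
for all $S$. Put $P_3=\bigoplus_S(R_S^\dag)_3\ot_k(R_S)_3$. Then $S\ot_\La P_3=(R_S)_3$ and $P_3\ot_\La S^\circ=(R_S^\dag)_3$.

\emph{Step 3.} Let $K_2$ be the kernel of $P_2\to P_1$, and let $V$ be the vector space of bimodule morphisms $t\co P_3\to K_2\cap\rad P_2$. Each $t$ gives a complex $P$ in degrees $0$ to $3$. The cokernel of $(R_S^\dag)_2\to(R_S^\dag)_1$ is isomorphic to $\rad(R_S^\dag)_0$, and $t$ induces a morphism from the first module to the second. Call $t$ \emph{right good} if this morphism is bijective for every $S$. Equivalently, $(S\ot_\La P)^\dag$ has simple $H_0$ and zero $H_1$. This is a Zariski open condition on $V$.

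Right good elements exist. Indeed, the exact sequence $P_2\to P_1\to P_0\to\La\to0$ splits on each side, so $S\ot_\La K_2$ is the kernel of $(R_S)_2\to(R_S)_1$. As $P_3$ is projective, the last differentials of the $R_S$ lift to a morphism $P_3\to K_2$. Its image lies in $\rad P_2$, since the $R_S$ are minimal. Symmetrically, the left good elements form a non-empty open subset of $V$. Since $k$ is infinite, we can choose $t$ both left and right good.

\emph{Step 4.} By \eqref{EqDual}, $P^\dag\ot_\La DS$ has simple $H_0$ and zero $H_1$ for all $S$. So the minimal model of $P^\dag$ as a complex of right modules vanishes in degree $1$. Therefore $H_1P^\dag=0$, and $L=H_0P^\dag$ is a projective right module with every $L\ot_\La DS$ one-dimensional. Thus $L\cong\La$ as a right module, and symmetrically as a left module. The left action is then given by an injective endomorphism of the algebra $\La$, which is an automorphism. So $L$ is invertible.

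The morphisms $P\to\La$ and $P^\dag\to L$ have $2$-connective fibres. They form a factorization of a class in $\HH_3(\La,L)$, which is non-degenerate by Lemma~\ref{LemFact}.
\end{proof}

\end{document}
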